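\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage{enumitem}
\setlist[enumerate]{font=\normalfont,label=\upshape{(\arabic*)}}
\usepackage[all,cmtip]{xy}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\WW}{\mathbb{W}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sA}{\mathcal{A}}
\newcommand{\sF}{\mathcal{F}}
\newcommand{\sI}{\mathcal{I}}
\newcommand{\sY}{\mathscr{Y}}
\newcommand{\sZ}{\mathscr{Z}}
\newcommand{\sU}{\mathscr{U}}
\newcommand{\sV}{\mathscr{V}}
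\newcommand{\sD}{\mathscr{D}}
\newcommand{\sP}{\mathscr{P}}
\newcommand{\inj}{\hookrightarrow}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\coker}{coker}

\begin{document}

\title[Jouanolou's trick for algebraic spaces]{Jouanolou's trick for algebraic spaces with applications to smooth affine models of motivic homotopy types}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14A20, 14F42, 14R25}
\keywords{Jouanolou's trick, algebraic spaces, \'etale neighborhoods, motivic homotopy theory}

\begin{abstract}
We show that every quasi-compact and quasi-separated algebraic space is the target of a smooth morphism from an affine scheme, all of whose fibers are affine spaces, and which has the lifting property for closed immersions of affine schemes. No hypothesis on line bundles, vector bundles or affineness of the diagonal is needed. It follows that every smooth, quasi-compact and quasi-separated algebraic space over an affine base has the motivic homotopy type of a smooth affine scheme.
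\end{abstract}

\maketitle

\section{Introduction}

Jouanolou's trick \cite[Lem.~1.5]{jouanolou} replaces a quasi-projective scheme with an affine scheme of the same homotopy type. We extend it to all quasi-compact and quasi-separated algebraic spaces. The proof glues affine schemes along \'etale neighborhoods and controls the result by rescaling arguments of the kind used by Elkik \cite{elkik} and Quillen \cite{quillen}.

\begin{theorem}[Jouanolou's trick for algebraic spaces]\label{T:main}
Let $X$ be a quasi-compact and quasi-separated algebraic space. There is an affine scheme $Y$ and a smooth surjective morphism $f\colon Y\to X$ of finite presentation with the following properties.
\begin{enumerate}
\item\label{TI:fibers} For every field $K$ and every $\Spec K\to X$, the fiber $Y\times_X\Spec K$ is an affine space over $K$.
\item\label{TI:soft} For every closed immersion $T_0\inj T$ of affine schemes and every commutative square
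\[
\xymatrix{T_0\ar[r]\ar@{^(->}[d] & Y\ar[d]^f\\ T\ar[r]\ar@{-->}[ur] & X,}
\]
there is a dashed arrow making both triangles commute.
\end{enumerate}
\end{theorem}

The case $T_0=\emptyset$ says that $Y(R)\to X(R)$ is surjective for every ring $R$. The hypotheses on $X$ cannot be weakened, since they follow from the existence of a quasi-compact smooth surjection from an affine scheme.

For quasi-projective schemes, Theorem~\ref{T:main} follows from Jouanolou's lemma. For schemes with an ample family of line bundles, it follows from Thomason's extension \cite[Prop.~4.4]{weibel}. In both cases $f$ is a torsor under a vector bundle. Gorinov and Kosolapov \cite{GK} recently constructed affine models without ample families; in particular, every complex variety receives a homotopy equivalence from an affine variety. Their models are typically neither smooth nor irreducible, even when $X$ is.

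In the generality of Theorem~\ref{T:main}, no kind of bundle will do. If $f$ is an affine morphism, then $Y\times_XY$ is affine, and so $X$ has affine diagonal. What happens instead can be seen for the quadric
\[
x_1y_1+\dots+x_ny_n=z(1-z),
\]
whose motivic homotopy type was found by Asok, Doran and Fasel \cite[Thm.~2]{ADF}. It maps smoothly to $\A^n$ with doubled origin. All the fibers are affine spaces, but the morphism is not affine when $n\geq 2$.

\subsection*{Application: Smooth affine models}
Many results in motivic homotopy theory \cite{MV} hold for smooth affine schemes, and it is a basic problem to decide which homotopy types these have; see \cite{ADF} and \cite[Introduction]{ADO}. By Thomason's result, every smooth scheme of finite type over a field with affine diagonal has a smooth affine model. The next theorem removes the hypothesis on the diagonal and allows algebraic spaces.

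\begin{theorem}[Existence of smooth affine models]\label{T:motivic}
Let $S$ be an affine scheme and let $X$ be a quasi-compact and quasi-separated algebraic space, smooth over $S$. Then the morphism $f\colon Y\to X$ of Theorem~\ref{T:main} is a motivic equivalence over $S$. In particular, $X$ has the motivic homotopy type of a smooth affine $S$-scheme.
\end{theorem}

For example, when $S$ is the spectrum of a field, affine representability \cite[Thm.~1]{AHW} now identifies the motivic homotopy classes of maps $X\to B\mathrm{GL}_r$ with the isomorphism classes of vector bundles of rank $r$ on $Y$.

\subsection*{Application: Cohomology and topology}
The morphism $f$ also preserves the usual invariants of singular spaces.

\begin{theorem}[Acyclicity]\label{T:acyclic}
Let $f\colon Y\to X$ be as in Theorem~\ref{T:main}.
\begin{enumerate}
\item If $n$ is invertible on $X$, then $L\to Rf_*f^*L$ is an isomorphism for every $L\in D^+(X_{\mathrm{\acute et}},\ZZ/n)$.
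\item If $X$ is separated and of finite type over $\CC$, then $Y(\CC)\to X(\CC)$ is a Serre fibration with contractible fibers.
\end{enumerate}
\end{theorem}

Thus every complex variety has an affine model that is smooth, normal or irreducible whenever the variety is. This strengthens the result of \cite{GK} quoted above.

\begin{remark}
Theorem~\ref{T:main} does not extend to all algebraic stacks. If $G$ is an affine algebraic group over a field, then a quasi-compact scheme over $BG$ can be surjective on all affine points only when $G$ is unipotent \cite{FFR}. We do not treat stacks here.
\end{remark}

\subsection*{Outline of the proof}
We add one affine stratum to $X$ at a time, so we must merge a cover of an open subspace with a cover of an \'etale neighborhood of its complement. These two covers need not be isomorphic on the overlap. When the complement is a divisor, we embed the punctured second cover in the first and fill in a very thin tube around it (Section~\ref{S:divisor}). This is a variant of the affine modifications used in \cite{ADO}. In Sections~\ref{S:zariski} and~\ref{S:existence} we reduce to the case of a divisor by adjoining partitions of unity and sections of coherent sheaves. The resulting functors are not representable, so we work with sheaves throughout.

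\section{Soft morphisms and devices}\label{S:soft}

This section sets up the class of covers that we will glue. In Sections~\ref{S:soft}--\ref{S:zariski}, $X$ is a quasi-separated algebraic space of finite type over $\ZZ$. Its diagonal is quasi-affine. Hence, if $Y$ and $T$ are affine schemes over $X$, then $Y\times_XT$ is a quasi-affine scheme. It is affine when $T$ is the spectrum of a field, as $T\to X$ is then an affine morphism.

A \emph{sheaf} is an \'etale sheaf of sets on the category of noetherian affine schemes over $X$. We regard noetherian algebraic spaces over $X$ as sheaves. A morphism of sheaves is called open, closed, \'etale or quasi-affine if it is representable by open immersions, closed immersions, \'etale morphisms or quasi-affine morphisms, respectively. Subscripts denote base change.

\subsection{Soft morphisms}
An \emph{\'etale neighborhood} of a closed subsheaf $\sZ\subseteq\sY$ is a quasi-affine \'etale morphism $\sV\to\sY$ that is an isomorphism over $\sZ$. We will use Nisnevich gluing freely: morphisms from $\sV$ and from $\sY\smallsetminus\sZ$ to a sheaf that agree on the fiber product come from a unique morphism on $\sY$.

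\begin{remark}\label{R:affine}
Let $S$ be a closed subscheme of an affine scheme $T$, and let $T'\to T$ be quasi-affine with a section over $S$. Then this section lies in an affine open subscheme of $T'$. Indeed, $S$ is closed in $\Spec\sO(T')$, so some function is $1$ on $S$ and vanishes on the complement of $T'$. In particular, every \'etale neighborhood of $S$ in $T$ contains an affine one.
\end{remark}

\begin{definition}
A \emph{lifting problem} for a morphism of sheaves $g\colon\sY'\to\sY$ consists of a closed immersion $T_0\inj T$ of noetherian affine schemes over $X$, a point $y\in\sY(T)$, and a lift $\sigma_0\in\sY'(T_0)$ of $y|_{T_0}$. We allow $T_0=\emptyset$. A \emph{solution} is a lift $\sigma\in\sY'(T)$ of $y$ extending $\sigma_0$.

We say that $g$ is \emph{soft} if every lifting problem has a solution. We say that $g$ is \emph{soft near} a closed subsheaf $\sZ\subseteq\sY$ if every lifting problem has a solution after pulling back to some affine \'etale neighborhood of $\sZ_T\subseteq T$.
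\end{definition}

Soft morphisms are stable under composition and base change, and torsors under vector bundles are soft. A soft morphism of finite type between noetherian schemes is smooth, by the infinitesimal criterion. For sheaves lying over $\sY$, the phrases ``near $\sZ$'' and ``neighborhood of $\sZ$'' refer to the inverse image of $\sZ$.

\begin{lemma}\label{L:near}
Let $\sZ\subseteq\sY$ be a closed subsheaf.
\begin{enumerate}
\item\label{LI:comp} Morphisms that are soft near $\sZ$ are stable under composition. They are soft near every closed subsheaf of $\sZ$.
\item\label{LI:etale} An \'etale neighborhood $\sV\to\sY$ of $\sZ$ is soft near $\sZ$.
\item\label{LI:cancel} Let $\sY'\to\sY$ be a morphism and $\sV\to\sY'$ an \'etale neighborhood of $\sZ$. In any lifting problem for $\sY'\to\sY$, the point $\sigma_0$ lifts to $\sV$ after $T$ is replaced with an affine \'etale neighborhood of $\sZ_T$. In particular, if $\sV\to\sY$ is soft near $\sZ$, then so is $\sY'\to\sY$.
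\end{enumerate}
\end{lemma}

\begin{proof}
Part \ref{LI:comp} is immediate. For \ref{LI:etale}, let $T'=T\times_\sY\sV$. Then $\sigma_0$ defines a section of the \'etale morphism $T'\times_TT_0\to T_0$. The complement of this section in $T'\times_TT_0$ is closed in $T'$ and does not meet $\sZ_{T'}$. Remove it and apply Remark~\ref{R:affine}. The projection to $\sV$ is then a solution.

For \ref{LI:cancel}, the scheme $T_0\times_{\sY'}\sV$ is an \'etale neighborhood of $\sZ_{T_0}$, so it has a section over the henselization of $T_0$ along $\sZ_{T_0}$. This henselization is $T_0\times_TT^h$, where $T^h$ is the henselization of $T$ along $\sZ_T$ \cite[Tag 0DYE]{stacks}. As $T^h$ is the limit of the affine \'etale neighborhoods of $\sZ_T$, the section is defined over one of them.
\end{proof}

\subsection{Devices}
A scheme $F$ over a field $K$ is a \emph{stable affine space} if $F\times\A^k\cong\A^n_K$ for some $k$ and $n$.

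\begin{lemma}\label{L:stable}
Let $F\to B$ be a morphism of finite type of noetherian algebraic spaces whose fibers are stable affine spaces.
\begin{enumerate}
\item\label{LI:uniform} For some $k$, all fibers of $F\times\A^k\to B$ are affine spaces.
\item\label{LI:asanuma} If $F\to B$ is smooth and affine and $B$ is a stable affine space over a field $K$, then so is $F$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part \ref{LI:uniform} follows by spreading out from a generic point of $B_{\mathrm{red}}$ and noetherian induction. In \ref{LI:asanuma} we may therefore assume that $B=\Spec R$, with $R$ a polynomial ring over $K$, and that the fibers are affine spaces. They have the same dimension because $F$ is connected. Asanuma's theorem \cite[Thm.~3.4]{asanuma} says that, for a flat affine morphism of finite type $F\to\Spec R$ with $R$ noetherian and all fibers isomorphic to $\A^r$, some $F\times\A^m$ is $R$-isomorphic to a vector bundle over $\A^m_R$. In our case this bundle is trivial by the Quillen--Suslin theorem \cite{quillen}.
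\end{proof}

\begin{definition}
A \emph{device} for a sheaf $\sY$ is a soft morphism $E\to\sY$ such that $E$ is an affine scheme, smooth over $X$, and the fiber $E_y$ over every field-valued point $y$ of $\sY$ is a stable affine space.
\end{definition}

For a coherent $\sO_X$-module $\sF$, let $\WW(\sF)$ be the sheaf $T\mapsto\Gamma(T,\sF_T)$. A sheaf is \emph{sublinear} if it is a subsheaf of some $\WW(\sF)$.

\begin{lemma}\label{L:devices}
Let $E\to\sY$ be a device. Let $\lambda\colon\sF\to\sO_X$ be a surjection of coherent modules and set $\sP=\lambda^{-1}(1)\subseteq\WW(\sF)$.
\begin{enumerate}
\item\label{LI:bundle} Any torsor under a vector bundle on $E$ is a device for $\sY$.
\item\label{LI:open} Every open subsheaf $\sU\subseteq\sY$ has a device.
\item\label{LI:up} The sheaf $\sY\times_X\sP$ has a device.
\item\label{LI:down} Any device for $\sP$ is a device for $X$.
\end{enumerate}
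\end{lemma}

\begin{proof}
Part \ref{LI:bundle} follows from Lemma~\ref{L:stable}\ref{LI:asanuma}. For \ref{LI:open}, let $g_1,\dots,g_m$ cut out the complement of $E_\sU$ in $E$. The affine scheme $\{\sum g_iw_i=1\}\subseteq E\times\A^m$ is a torsor under a vector bundle on $E_\sU$, and hence a device for $\sU$ for the same reason.

For \ref{LI:up}, note that $\lambda$ splits over every affine scheme, so $\sP$ is a torsor under $\WW(\ker\lambda)$. A point of $\sP(E)$ and a surjection $\sO_E^m\to(\ker\lambda)_E$ give a morphism $E\times\A^m\to E\times_X\sP$. It is soft because, for a surjection of $R$-modules $R^m\to M$ and an ideal $J$, the map
\[
R^m\to M\times_{M/JM}(R/J)^m
\]
is surjective. Hence $E\times\A^m\to\sY\times_X\sP$ is soft. Its fiber over a field-valued point $(y,p)$ is a torsor under a vector bundle on $E_y$, since the pull-back of $\ker\lambda$ to $E_y$ is free.

For \ref{LI:down}, let $H\to\sP$ be a device. The morphism $\sP\to X$ is soft, as sections of a coherent module extend from a closed subscheme of an affine scheme. So $H\to X$ is soft. If $x$ is a field-valued point of $X$, then $\sP_x$ is an affine space and $H_x$ is affine. The morphism $H_x\to\sP_x$ is soft, hence smooth, and Lemma~\ref{L:stable}\ref{LI:asanuma} applies.
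\end{proof}

\section{Gluing along a divisor}\label{S:divisor}

In this section we fix a sheaf $\sY$, a closed subsheaf $\sD\subseteq\sY$, an \'etale neighborhood $\sV\to\sY$ of $\sD$, and a function $t$ on $\sV$ whose zero scheme is the inverse image of $\sD$. We allow $t$ to be a zero-divisor. We write $\sY^\circ=\sY\smallsetminus\sD$, and $T^\circ=T\times_\sY\sY^\circ$ for any $T$ over $\sY$. If $T$ is affine, then so is $T^\circ$, because $\sD_T$ is \'etale-locally principal.

\begin{theorem}[Gluing along a divisor]\label{T:divisor}
Suppose that $\sY$ is sublinear. If $\sY^\circ$ and $\sV$ have devices, then so does $\sY$.
\end{theorem}

The proof has two parts: the construction of an affine scheme $Y\to\sY$ (Proposition~\ref{P:tube}) and a local criterion for solving lifting problems (Proposition~\ref{P:patch}). Both will be used again in Section~\ref{S:zariski}.

\subsection{Filling in a tube}

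\begin{proposition}\label{P:tube}
Suppose that $\sY^\circ$ has a device. Let $E$ be an affine scheme, smooth over $X$, and let $E\to\sV$ be a morphism such that $E^\circ\to\sV^\circ$ is soft. Then there is a commutative diagram
\[
\xymatrix{P\ar[r]\ar[d] & E'\ar[r] & E\ar[r] & \sV\ar[d]\\ Y\ar[rrr] &&& \sY}
\]
in which
\begin{enumerate}
\item $P$ and $Y$ are affine schemes, smooth over $X$, and $E'\to E$ is a vector bundle;
\item $P\to E'$ and $P\to Y$ are \'etale neighborhoods of $\sD$; and
\item $Y^\circ\to\sY^\circ$ is a device.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $H\to\sY^\circ$ be a device.

\smallskip\noindent
\textbf{Step 1: An embedding with free conormal bundle.}
Choose a vector bundle $N$ on $E$ such that $\Omega_{E/X}\oplus N$ is free. After replacing $E$ with $\Spec\Sym N$, we may assume that $\Omega_{E/X}$ is free. In the same way we may assume that $\Omega_{H/X}$ is free. Write $E=\Spec A$ and $S=E^\circ=\Spec A_t$.

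As $H\to\sY^\circ$ is soft, there is a morphism $S\to H$ over $\sY$. After replacing $H$ with $H\times\A^k$, we may take it to be a closed immersion. Its conormal bundle is the kernel of $\Omega_{H/X}|_S\to\Omega_{S/X}$, so it is stably free. Enlarging $k$, we may assume that it is free. Choose $y_1,\dots,y_r\in\sO(H)$ that vanish on $S$ and give a basis of it.

\smallskip\noindent
\textbf{Step 2: A retraction.}
The quasi-affine \'etale morphism $H\times_\sY\sV\to H$ has a section over $S$. By Remark~\ref{R:affine}, this section is a closed subscheme $S\inj P^\circ$ of an affine open $P^\circ\subseteq H\times_\sY\sV$. Since $S\to\sV^\circ$ is soft, the identity of $S$ extends to a morphism $\psi\colon P^\circ\to S$ over $\sV$. The morphism
\[
(\psi,y_1,\dots,y_r)\colon P^\circ\to\A^r_S
\]
of smooth $X$-schemes induces an isomorphism on differentials along $S$. After shrinking $P^\circ$ around $S$, it is \'etale.

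\smallskip\noindent
\textbf{Step 3: Extension across $t=0$.}
By \cite[Tag 00U9]{stacks}, there is a presentation
\[
\sO(P^\circ)=A_t[x,y]/(g),\qquad x=(x_1,\dots,x_m),\quad g=(g_1,\dots,g_m),
\]
with $\det(\partial g/\partial x)$ invertible on $P^\circ$. Translate $x$ so that $S$ is given by $x=y=0$. Then $g$ has no constant term and $(\partial g/\partial x)(0,0)\in\mathrm{GL}_m(A_t)$. Multiply $g$ by the inverse of this matrix and add suitable linear forms in $y$ to the $x_i$. We obtain
\[
g=x+(\text{terms of degree at least $2$ in $x$ and $y$}).
\]

Let $a_1=t,a_2,\dots,a_s$ generate the ring $A$, and let $a_0=t^{-1}\in A_t$. Choose $b_j\in\sO(H)$ restricting to $a_j$ on $S$. Each $b_j-a_j\in\sO(P^\circ)$ is represented by a polynomial $h_j\in A_t[x,y]$ without constant term. If $M$ is large, then there are polynomials $g'$ and $h'_j$ with coefficients in $A$ such that, in $A_t[x',y']$,
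\begin{equation}\label{E:rescale}
t^{-M}g(t^Mx',t^My')=x'+tg'(x',y'),\qquad h_j(t^Mx',t^My')=t^2h'_j(x',y').
\end{equation}
Let $\Delta=\det(1+t\,\partial g'/\partial x')$ and set
\[
E'=\Spec A[y'],\qquad P=\Spec A[x',y',\Delta^{-1}]/(x'+tg').
\]
Then $P\to E'$ is \'etale and is an isomorphism modulo $t$. The substitution $x=t^Mx'$, $y=t^My'$ identifies $P[1/t]$ with $P^\circ$, and $P\to E$ extends $\psi$.

\smallskip\noindent
\textbf{Step 4: Density.}
Let $B$ and $C$ be the images of $\sO(H)$ and $\sO(P)$ in $\sO(P^\circ)=C[1/t]$. We claim that
\begin{equation}\label{E:dense}
\sO(P^\circ)=B+t^nC\quad\text{for all }n\geq 0.
\end{equation}
By \eqref{E:rescale}, we have $b_j\in a_j+t^2C$. Taking powers of $b_0$ and $b_1$, we see that $B$ contains an element of $t^n(1+tC)$ for every $n\in\ZZ$. Also $b_0^My_i\in y'_i+tC$. The ring $C/tC$ is generated by $a_1,\dots,a_s$ and the $y'_i$, so $B\cap C\to C/tC$ is surjective. These facts give $t^nC\subseteq B+t^{n+1}C$ for every $n\in\ZZ$, and \eqref{E:dense} follows by iteration.

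\smallskip\noindent
\textbf{Step 5: The pushout is affine.}
Let $Y$ be the pushout of the open immersion $P^\circ\subseteq P$ along the \'etale morphism $P^\circ\to H$ \cite[Thm.~C]{rydh-devissage}. It is an algebraic space containing $H$ as an open subspace, $P\to Y$ is \'etale, $P\times_YH=P^\circ$, and $P\times_YP$ is the union of the diagonal and $P^\circ\times_HP^\circ$. In particular, $Y$ is quasi-compact and quasi-separated. The morphisms $H\to\sY$ and $P\to\sY$ agree on $P^\circ$, so they define $Y\to\sY$. By construction, $Y$ is smooth over $X$, we have $Y^\circ=H$, and $P\to Y$ is an isomorphism over $\sD$.

It remains to show that $Y$ is affine. By Serre's criterion for quasi-compact and quasi-separated algebraic spaces \cite[Thm.~8.7]{rydh-approx}, it suffices to show that $\mathrm{H}^1(Y,\mathcal{G})=0$ for every quasi-coherent module $\mathcal{G}$. Since $H$ and $P$ are affine, the Mayer--Vietoris sequence identifies this group with the cokernel of
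\[
\mathcal{G}(H)\oplus\mathcal{G}(P)\longrightarrow\mathcal{G}(P^\circ)=\sO(P^\circ)\otimes_{\sO(H)}\mathcal{G}(H)=\mathcal{G}(P)[1/t].
\]
Let $c\in\sO(P^\circ)$ and $u\in\mathcal{G}(H)$. Choose $n$ such that $t^nu|_{P^\circ}$ comes from $\mathcal{G}(P)$. By \eqref{E:dense}, we can write $c=b+t^nc'$ with $b\in B$ and $c'\in C$. Then $cu=bu+c't^nu$ is in the image, so the cokernel vanishes.
\end{proof}

\subsection{Patching solutions}
We need the following property of Ferrand pushouts. If $A_1\to A_0$ is a surjection of rings and $A_2\to A_0$ is any homomorphism, then $\Spec(A_1\times_{A_0}A_2)$ is the pushout of $\Spec A_1\leftarrow\Spec A_0\to\Spec A_2$ in the category of quasi-separated schemes; see \cite[Thm.~5.1]{ferrand} and \cite[Thm.~1.8]{AHHR}. It gives a relative form of the rescaling argument of \cite{quillen}.

\begin{lemma}\label{L:rescale}
Let $T=\Spec R$, let $T_0=V(J)$, and let $u\in R$. Let $Q\to T$ be a scheme of finite presentation with a section $q$. Let $h\colon\A^N_{T[1/u]}\to Q$ be a $T$-morphism that agrees with the constant morphism $q$ on the zero section and over $T_0$. Then for some $k\geq0$ there is a $T$-morphism $h'\colon\A^N_T\to Q$ that agrees with $q$ on the zero section and over $T_0$, and such that $h'(w)=h(u^kw)$ over $T[1/u]$.
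\end{lemma}

\begin{proof}
Let $\mathfrak{a}\subseteq R[w]$ be the ideal of polynomials with coefficients in $J$ and no constant term. It defines the union of the zero section and $\A^N_{T_0}$. This union is the pushout of its two pieces, so $h$ agrees with $q$ on $V(\mathfrak{a}_u)$. Hence $h$ and $q$ define a $T$-morphism $\Spec C\to Q$, where
\[
C=R\times_{R_u[w]/\mathfrak{a}_u}R_u[w]=R\oplus\mathfrak{a}_u.
\]
The ring $C$ is the colimit of copies of $C'=R\oplus\mathfrak{a}\subseteq R[w]$ along the substitution $w\mapsto uw$; the $k$th copy maps to $C$ by $w\mapsto u^{-k}w$. As $Q$ is of finite presentation, our morphism factors through the spectrum of the $k$th copy for some $k$. Let $h'$ be the composite $\A^N_T\to\Spec C'\to Q$. It agrees with $q$ on $V(\mathfrak{a})$ because $C'/\mathfrak{a}=R$.
\end{proof}

\begin{proposition}\label{P:patch}
Suppose that $\sY$ is sublinear. Let $Y$ be an affine scheme of finite type over $\ZZ$ and let $Y\to\sY$ be a morphism such that $Y^\circ\to\sY^\circ$ is soft. If a lifting problem $(T_0\inj T,y,\sigma_0)$ for $Y\to\sY$ has a solution $\sigma'$ over an affine \'etale neighborhood $T'$ of $\sD_T$, then it has a solution.
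\end{proposition}

\begin{proof}
Embed $\sY$ in $\WW(\sF)$. Write $T=\Spec R$, $T'=\Spec R'$ and $T_0=\Spec R_0$. After refining $T'$, we may assume that $T'\to\sY$ lifts to $\sV$, so that $\sD_{T'}=V(t)$. Choose $c\in R'^N$ defining a closed immersion $T'\inj\A^N_T$.

\smallskip\noindent
\textbf{Step 1: A family of solutions over $T^\circ$.}
Let $\Sigma\subseteq\A^N_T$ be the union of $T'$ and $\A^N_{T_0}$. The points $\sigma'$ and $\sigma_0$ agree on the intersection $T'\times_TT_0$, so they glue to a $T$-morphism $\Sigma\to Y\times_XT$. We claim that it lies over $y$. Let $F=\Gamma(T,\sF_T)$ and consider the exact sequence
\[
0\to\sO(\Sigma)\to R'\oplus R_0[w]\to R'\otimes_RR_0\to0.
\]
Since $R'$ is a quotient of $R[w]$ and is flat over $R$, the map
\[
\Tor_1^R(F,R_0[w])\to\Tor_1^R(F,R'\otimes_RR_0)
\]
is surjective. Hence $F\otimes_R\sO(\Sigma)\to F\otimes_R(R'\oplus R_0[w])$ is injective, which proves the claim.

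Since $Y^\circ\to\sY^\circ$ is soft and $T^\circ$ is affine, the restriction to $\Sigma^\circ$ extends to a morphism $b\colon\A^N_{T^\circ}\to Y$ lying over $y$.

\smallskip\noindent
\textbf{Step 2: Choosing a member of the family.}
Over $T'^\circ=T'[1/t]$, define $h(w)=b(c+w)$. It agrees with $\sigma'$ on the zero section and over $T_0$. Apply Lemma~\ref{L:rescale} to $Y\times_XT'\to T'$. We obtain $h'\colon\A^N_{T'}\to Y$, agreeing with $\sigma'$ on the zero section and over $T_0$, such that
\[
h'(w)=b(c+t^kw)\quad\text{over }T'^\circ.
\]
The image of $h'$ in $\WW(\sF)$ differs from $y$ by an element of $(F\otimes_RR')[w]$. This element has no constant term and is killed by a power of $t$. So, after replacing $h'(w)$ with $h'(t^jw)$ and $k$ with $k+j$ for large $j$, the morphism $h'$ lies over $y$.

As $T'$ is an \'etale neighborhood of $\sD_T$, the map $R\to R'/t^kR'$ is surjective. Choose $d\in R^N$ and $\delta\in R'^N$ with $d=c+t^k\delta$. The points $b(d)\in Y(T^\circ)$ and $h'(\delta)\in Y(T')$ agree over $T'^\circ$. Both lie over $y$, and both agree with $\sigma_0$ over $T_0$. They glue to a solution.
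\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:divisor}]
Apply Proposition~\ref{P:tube} to a device $E\to\sV$. By Lemma~\ref{L:near}, the composite $P\to E'\to E\to\sV\to\sY$ is soft near $\sD$, and hence so is $Y\to\sY$. By Proposition~\ref{P:patch}, the morphism $Y\to\sY$ is soft. Its fibers over $\sY^\circ$ are those of a device, and its fibers over $\sD$ are those of the device $E'\to\sV$.
\end{proof}

\section{Gluing along open subsheaves}\label{S:zariski}

Next we glue devices over an open covering. A partition of unity supplies the divisor required in Section~\ref{S:divisor}.

\begin{theorem}[Zariski gluing]\label{T:zariski}
Let $\sY$ be a sublinear sheaf and let $\sZ_1,\sZ_2\subseteq\sY$ be disjoint closed subsheaves. If $\sY\smallsetminus\sZ_1$ and $\sY\smallsetminus\sZ_2$ have devices, then so does $\sY$.
\end{theorem}

\begin{proof}
For an affine scheme over $\sY$, let $I_i$ denote the ideal of the inverse image of $\sZ_i$. Let $\sZ=\sZ_1\amalg\sZ_2$, the closed subsheaf defined by $I_1I_2$.

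\smallskip\noindent
\textbf{Step 1: Construction of $Y$.}
Define a sublinear sheaf $\sY'\subseteq\sY\times\A^2$ by
\[
\sY'(T)=\{(y,z_1,z_2): z_1\in I_1,\ z_2\in I_2,\ z_1+z_2=1\}.
\]
Let $t=z_1z_2$ and $\sD=V(t)\subseteq\sY'$. Let $\sV_1=\sY'[1/z_2]$ and $\sV_2=\sY'[1/z_1]$. Then $\sV=\sV_1\amalg\sV_2$ is an \'etale neighborhood of $\sD$, and
\[
\sV_1^\circ=\sV_2^\circ=\sY'^\circ=(\sY\smallsetminus\sZ)\times(\A^1\smallsetminus\{0,1\}).
\]

Let $G_1\to\sY\smallsetminus\sZ_2$ be a device, and let $g=(g_1,\dots,g_n)$ generate $I_1$ on $G_1$. Set
\[
E_1=\{(e,w)\in G_1\times\A^n: 1-g(e)\cdot w\text{ is invertible}\}.
\]
This affine scheme maps to $\sV_1$ by $z_1=g(e)\cdot w$. The scheme $E_1^\circ$ is a torsor under a vector bundle on $G_1\times_\sY\sY'^\circ$, so it is a device for $\sY'^\circ$. Define $G_2$ and $E_2\to\sV_2$ symmetrically, and let $E=E_1\amalg E_2$. Proposition~\ref{P:tube}, applied to $\sY'$, gives morphisms
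\[
Y\longleftarrow P\longrightarrow E'\longrightarrow E
\]
over $\sY'$. We will show that $Y\to\sY$ is a device. Note that $E\to\sV$ need not be soft, so Theorem~\ref{T:divisor} does not apply directly.

\smallskip\noindent
\textbf{Step 2: The morphism $Y\to\sY$ is soft near $\sZ$.}
The morphism $E\to\sY$ factors as
\[
E\to(G_1\times\A^n)\amalg(G_2\times\A^{n'})\to(\sY\smallsetminus\sZ_2)\amalg(\sY\smallsetminus\sZ_1)\to\sY.
\]
The first and last morphisms are \'etale neighborhoods of $\sZ$, and the middle one is soft. As $t\in I_1I_2$, the inverse image of $\sZ$ in $\sY'$ is contained in $\sD$. So $P\to E'$ and $P\to Y$ are also \'etale neighborhoods of $\sZ$. The assertion now follows from Lemma~\ref{L:near}.

\smallskip\noindent
\textbf{Step 3: The morphism $Y\to\sY$ is soft.}
Let $(T_0\inj T,y,\sigma_0)$ be a lifting problem, with $T_0=V(J)$. Set $T_+=V(JI_1I_2)$. This contains $T_0$ and coincides with it away from $\sZ_T$. By Step 2, there is a solution on an \'etale neighborhood of $\sZ_T$. Restrict it to the inverse image of $T_+$ and glue it to $\sigma_0|_{T_0\smallsetminus\sZ_T}$. This gives $\sigma_+\in Y(T_+)$, lying over $y$ and extending $\sigma_0$.

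The image of $\sigma_+$ in $\sY'$ gives a function $z_1$ on $T_+$. Extend it to $T$ and set $z_2=1-z_1$. Since $JI_1I_2\subseteq I_i$, we have $z_i\in I_i$. We obtain a point $y'=(y,z_1,z_2)\in\sY'(T)$. It suffices to solve the lifting problem $(T_0\inj T,y',\sigma_0)$ for $Y\to\sY'$. By Proposition~\ref{P:patch}, we are free to replace $T$ with affine \'etale neighborhoods of $\sD_T$.

By Lemma~\ref{L:near}\ref{LI:cancel}, we may assume that $\sigma_+$ lifts to $\rho_+\in P(T_+)$. By Lemma~\ref{L:near}\ref{LI:etale}, we may assume that the image of $\rho_+$ in $\sV$ extends to a lift $T\to\sV$ of $y'$. This splits $T$ into two open and closed parts, and by symmetry we may assume that $T$ maps to $\sV_1$.

The image of $\rho_+$ in $E_1$ is a pair $(e_+,w_+)$. Since $G_1\to\sY\smallsetminus\sZ_2$ is soft, it extends to $(e,w)\in(G_1\times\A^n)(T)$ lying over $y$. Then
\[
z_1-g(e)\cdot w\in JI_1I_2\subseteq J\cdot(g_1(e),\dots,g_n(e)).
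\]
So we can add elements of $J$ to the coordinates of $w$ to achieve $z_1=g(e)\cdot w$. As $z_2$ is invertible, $(e,w)$ is now a point of $E_1(T)$. It lies over $y'$ and agrees with the image of $\rho_+$ on $T_0$.

Finally, $P\to E$ is soft near $\sD$. After refining $T$ once more, $(e,w)$ therefore lifts to a point of $P(T)$ extending $\rho_+|_{T_0}$. Its image in $Y$ is a solution.

\smallskip\noindent
\textbf{Step 4: The fibers.}
Let $y\in\sY(K)$ for a field $K$. Since $\sY$ is sublinear, $Y_y$ is a closed subscheme of $Y\times_X\Spec K$, so it is affine. If $y\in\sZ_1$, then $Y_y\cong E'_y$ is a vector bundle over $(G_1)_y\times\A^n$, and hence a stable affine space. The case $y\in\sZ_2$ is the same.

If $y\notin\sZ$, then $\sY'_y=\A^1_K$ with coordinate $z_1$. Over $\A^1_K\smallsetminus\{0,1\}$, the morphism $Y_y\to\A^1_K$ is a base change of a device. So there it is smooth, with stable affine spaces as fibers. The vector $g$ is unimodular on $(G_1)_y$. Hence $(E_1)_y\to\A^1_K$ is smooth, and its fiber over $0$ is a vector bundle on $(G_1)_y$. Using the \'etale neighborhoods $Y\leftarrow P\to E'$, we conclude that $Y_y\to\A^1_K$ is smooth over $0$ and that its fiber there is a stable affine space. The same holds over $1$. By Lemma~\ref{L:stable}\ref{LI:asanuma}, $Y_y$ is a stable affine space.
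\end{proof}

\section{Existence of devices}\label{S:existence}

We now prove Theorem~\ref{T:main}. The inductive step is the following proposition. In its proof we pass to a soft cover of $X$ on which, Zariski-locally, the stratum $Z$ lies in a divisor that lifts to an affine \'etale neighborhood of $Z$.

\begin{proposition}\label{P:stratum}
Let $X$ be a quasi-separated algebraic space of finite type over $\ZZ$, and let $Z\inj X$ be a closed subspace that is an affine scheme. If $U=X\smallsetminus Z$ has a device, then so does $X$.
\end{proposition}

\begin{proof}
\textbf{Step 1: An \'etale neighborhood and its compactification.}
By \cite[Thm.~1.2]{AHHR}, an \'etale morphism from an affine scheme to a closed subspace of a quasi-separated algebraic space is the restriction of an \'etale morphism from an affine scheme to the whole space. Applying this to the identity of $Z$, we get an \'etale morphism $V\to X$ with $V$ affine and $V_Z=Z$. By Zariski's Main Theorem \cite[Thm.~16.5]{LMB}, $V$ is open in an algebraic space $\overline{V}$ that is finite over $X$. Let $\sA$ be the corresponding coherent $\sO_X$-algebra, and let $\partial=\overline{V}\smallsetminus V$ with its reduced structure.

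Let $\sI$ be the ideal of $Z$. The subspace $V_Z\subseteq\overline{V}_Z$ is open, and it is closed because it is a section over $Z$. Let $\varepsilon\in\Gamma(X,\sA/\sI\sA)$ be the idempotent that is $0$ on $V_Z$ and $1$ on its complement. Set
\[
\sF=\{(s,c)\in\sA\oplus\sO_X: s\equiv c\varepsilon\bmod\sI\sA\}.
\]
The second projection $\lambda\colon\sF\to\sO_X$ is surjective. By Lemma~\ref{L:devices}\ref{LI:down}, it is enough to find a device for $\sP=\lambda^{-1}(1)\subseteq\WW(\sF)$.

\smallskip\noindent
\textbf{Step 2: A divisor containing $Z$.}
A point of $\sP(T)$ determines a function $s$ on $\overline{V}_T$ that restricts to $\varepsilon$ over $Z_T$. Let $D_T\subseteq\overline{V}_T$ be its zero scheme. Then $D_T\to T$ is finite, and its restriction over $Z_T$ is $V\times_XZ_T\cong Z_T$. Consider the coherent $\sO_T$-module
\[
\coker(\sO_T\to\sO_{D_T})\oplus\sO_{D_T\cap\partial_T}.
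\]
Its formation commutes with base change, and its restriction to $Z_T$ is zero. Its zeroth Fitting ideal therefore defines a closed subsheaf $\sZ_2\subseteq\sP$ that is disjoint from $\sZ_1=Z\times_X\sP$. Let $\sY=\sP\smallsetminus\sZ_2$.

For $T$ over $\sY$, the morphism $D_T\to T$ is a closed immersion and $D_T\subseteq V_T$. So the $D_T$ define a closed subsheaf $\sD\subseteq\sY$ containing $\sZ_1$, together with a section of the \'etale morphism $V\times_X\sD\to\sD$. The image of this section is open in $V\times_X\sD$. Remove its complement in $V\times_X\sD$ from $V\times_X\sY$, and call the resulting open subsheaf $\sV$. Then $\sV\to\sY$ is an \'etale neighborhood of $\sD$, and the inverse image of $\sD$ in $\sV$ is the zero scheme of $s$. This is the situation of Section~\ref{S:divisor}.

\smallskip\noindent
\textbf{Step 3: Gluing.}
The identity of $V$ is a device for $V$, and $U$ has a device by assumption. By Lemma~\ref{L:devices}\ref{LI:open} and \ref{LI:up}, every open subsheaf of $V\times_X\sP$ or of $U\times_X\sP$ has a device. This applies to $\sV$, to $\sY\smallsetminus\sD$ and to $\sP\smallsetminus\sZ_1$. By Theorem~\ref{T:divisor}, the sheaf $\sY=\sP\smallsetminus\sZ_2$ has a device. By Theorem~\ref{T:zariski}, so does $\sP$.
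\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
By noetherian approximation \cite[Thm.~1.2.2]{CLO}, there is an affine morphism from $X$ to a quasi-separated algebraic space of finite type over $\ZZ$. The conclusion of the theorem is stable under affine base change. So we may assume that $X$ is of finite type over $\ZZ$.

The empty subspace has a device. Let $U\subseteq X$ be maximal among the open subspaces that have one. If $U\neq X$, then the reduced complement of $U$ contains a non-empty open subspace $Z$ that is an affine scheme \cite[Tag 06NH]{stacks}. Proposition~\ref{P:stratum}, applied to the open subspace $U\cup Z$ of $X$, contradicts maximality. Hence there is a device $Y\to X$.

By Lemma~\ref{L:stable}\ref{LI:uniform}, property \ref{TI:fibers} holds after replacing $Y$ with $Y\times\A^k$. Property \ref{TI:soft} holds when $T$ is noetherian, by softness. An arbitrary closed immersion of affine schemes is a cofiltered limit of closed immersions of affine schemes of finite type over $\ZZ$. As $X$ and $Y$ are of finite presentation over $\ZZ$, any square as in \ref{TI:soft} descends to one of these, which proves the general case.
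\end{proof}

\section{Homotopy types}

It remains to deduce the two applications. The passage from a lifting property for closed immersions to an $\A^1$-equivalence is the argument of \cite[Lem.~4.1]{HJNTY}, which we recall.

\begin{proof}[Proof of Theorem~\ref{T:motivic}]
Let $\mathscr{C}$ be the category of smooth affine $S$-schemes. Motivic spaces over $S$ form a localization of the $\infty$-category of presheaves of spaces on $\mathscr{C}$ \cite[\S3.3]{AHW}. We show that $f$ is already an $\A^1$-equivalence of presheaves on $\mathscr{C}$. The presheaf $X$ is a colimit of objects $T\in\mathscr{C}$, and colimits of presheaves are universal. So it suffices to treat the morphisms $Q=Y\times_XT\to T$.

Regard the quasi-affine scheme $Q$ as a presheaf on $\mathscr{C}/T$. Let $\Delta^\bullet$ be the standard cosimplicial affine space and set $\Sing(Q)(T')=Q(\Delta^\bullet_{T'})$. The boundary $\partial\Delta^n_{T'}$ is obtained from its faces by iterated pushouts along closed immersions. Hence a map from the boundary of the $n$-simplex to $\Sing(Q)(T')$ is a $T$-morphism $\partial\Delta^n_{T'}\to Q$. By Theorem~\ref{T:main}\ref{TI:soft}, it extends to $\Delta^n_{T'}$. This holds for all $n\geq0$, so $\Sing(Q)(T')$ is a contractible Kan complex.

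The morphism $Q\to\Sing(Q)$ is an $\A^1$-equivalence \cite[\S2.3]{MV}. Thus $Q\to T$ is an $\A^1$-equivalence of presheaves on $\mathscr{C}/T$. The forgetful functor to presheaves on $\mathscr{C}$ preserves colimits and the projections $\A^1_{T'}\to T'$, so it preserves $\A^1$-equivalences.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:acyclic}]
The first assertion is \'etale-local on $X$. So we may replace $f$ with a smooth, separated morphism of schemes, of finite presentation over an affine base, whose fibers are affine spaces of a fixed dimension $d$. Then $f^!=f^*(d)[2d]$ by Poincar\'e duality. By proper base change and the computation of the compactly supported cohomology of $\A^d$, the trace map $Rf_!f^!L\to L$ is an isomorphism on stalks. Hence $f^!$ is fully faithful, and so is $f^*$. This is the assertion.

For the second, let $T\to X$ be \'etale with $T$ affine. As $X$ is separated, $Y_T$ is affine, so there is a closed immersion $Y_T\inj\A^N_T$. By Theorem~\ref{T:main}\ref{TI:soft}, it has a retraction over $T$. Thus $Y_T(\CC)\to T(\CC)$ is a retract of a trivial bundle, and hence a Serre fibration. The maps $T(\CC)\to X(\CC)$ are local homeomorphisms that cover $X(\CC)$, and being a Serre fibration is local on the base. The fibers are contractible by Theorem~\ref{T:main}\ref{TI:fibers}.
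\end{proof}

\begin{thebibliography}{HJNTY}

\bibitem[AHHR]{AHHR}
J.~Alper, J.~Hall, D.~Halpern-Leistner and D.~Rydh, \emph{Artin algebraization for pairs with applications to the local structure of stacks and Ferrand pushouts}, Forum Math. Sigma \textbf{12} (2024).

\bibitem[Asa]{asanuma}
T.~Asanuma, \emph{Polynomial fibre rings of algebras over Noetherian rings}, Invent. Math. \textbf{87} (1987), 101--127.

\bibitem[ADF]{ADF}
A.~Asok, B.~Doran and J.~Fasel, \emph{Smooth models of motivic spheres and the clutching construction}, Int. Math. Res. Not. (2017), no.~6, 1890--1925.

\bibitem[AD\O]{ADO}
A.~Asok, A.~Dubouloz and P.~A.~{\O}stv{\ae}r, \emph{Geometric models for algebraic suspensions}, arXiv:2112.08241.

\bibitem[AHW]{AHW}
A.~Asok, M.~Hoyois and M.~Wendt, \emph{Affine representability results in $\A^1$-homotopy theory, I: Vector bundles}, Duke Math. J. \textbf{166} (2017), 1923--1953.

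\bibitem[CLO]{CLO}
B.~Conrad, M.~Lieblich and M.~Olsson, \emph{Nagata compactification for algebraic spaces}, J. Inst. Math. Jussieu \textbf{11} (2012), 747--814.

\bibitem[Elk]{elkik}
R.~Elkik, \emph{Solutions d'\'equations \`a coefficients dans un anneau hens\'elien}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{6} (1973), 553--603.

\bibitem[Fer]{ferrand}
D.~Ferrand, \emph{Conducteur, descente et pincement}, Bull. Soc. Math. France \textbf{131} (2003), 553--585.

\bibitem[FFR]{FFR}
U.~A.~First, M.~Florence and Z.~Rosengarten, \emph{Algebraic groups with torsors that are versal for all affine varieties}, preprint.

\bibitem[GK]{GK}
A.~G.~Gorinov and E.~S.~Kosolapov, \emph{Affine models for Noetherian schemes}, arXiv:2605.25249.

\bibitem[HJNTY]{HJNTY}
M.~Hoyois, J.~Jelisiejew, D.~Nardin, B.~Totaro and M.~Yakerson, \emph{The Hilbert scheme of infinite affine space and algebraic K-theory}, arXiv:2002.11439.

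\bibitem[Jou]{jouanolou}
J.-P.~Jouanolou, \emph{Une suite exacte de Mayer--Vietoris en K-th\'eorie alg\'ebrique}, Algebraic K-theory I, Lecture Notes in Math. 341, Springer, 1973, 293--316.

\bibitem[LMB]{LMB}
G.~Laumon and L.~Moret-Bailly, \emph{Champs alg\'ebriques}, Springer, 2000.

\bibitem[MV]{MV}
F.~Morel and V.~Voevodsky, \emph{$\A^1$-homotopy theory of schemes}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{90} (1999), 45--143.

\bibitem[Qui]{quillen}
D.~Quillen, \emph{Projective modules over polynomial rings}, Invent. Math. \textbf{36} (1976), 167--171.

\bibitem[Ryd11]{rydh-devissage}
D.~Rydh, \emph{\'Etale d\'evissage, descent and pushouts of stacks}, J. Algebra \textbf{331} (2011), 194--223.

\bibitem[Ryd15]{rydh-approx}
D.~Rydh, \emph{Noetherian approximation of algebraic spaces and stacks}, J. Algebra \textbf{422} (2015), 105--147.

\bibitem[Stacks]{stacks}
The Stacks Project Authors, \emph{The Stacks Project}, \url{https://stacks.math.columbia.edu}.

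\bibitem[Wei]{weibel}
C.~A.~Weibel, \emph{Homotopy algebraic K-theory}, Algebraic K-theory and algebraic number theory, Contemp. Math. 83, Amer. Math. Soc., 1989, 461--488.

\end{thebibliography}

\end{document}
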